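# Planar sandpiles can be predicted in subpolynomial space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Predicting the abelian sandpile is P-complete in dimension three and is in NC in dimension one. Moore and Nilsson left dimension two open in 1999. We show that the final state of a sandpile on any planar graph can be computed in space, and hence in parallel depth, $2^{O(\sqrt{\log n\log\log n})}$. So the two-dimensional problem is not P-complete unless every problem in P can be solved in space $n^{o(1)}$. We also show that testing recurrence on the square lattice is in $\mathrm{NC}^2$.

## 1. The problem and the results

Latapy, Mantaci, Morvan and Phan use the order structure of a one-dimensional sand pile to compute with it efficiently. They end by proposing to carry such ideas to general chip-firing games. The central computational question of their field concerns the two-dimensional model described in their introduction: does it have enough structure to be predicted without being simulated?

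Let $G$ be a connected loopless multigraph with a nonempty set of sinks, and put $\sigma(x)\ge0$ grains on every other vertex. A non-sink vertex with at least $\deg x$ grains may *topple*, sending one grain along each of its edges. The process terminates. The final configuration and the *odometer*, which counts the topplings at each vertex, do not depend on the order of topplings [D, BLS]. *Prediction* means computing them, or deciding whether a given vertex topples.

**Previous results.**

- Moore and Nilsson [MN] proved that prediction and recurrence testing on $\mathbb Z^d$ are P-complete for $d\ge3$, and that prediction is in NC for $d=1$. They left $d=2$ open. Miltersen [M] sharpened the one-dimensional bound.
- Gajardo and Goles [GG] proved that signals cannot be crossed in the natural way for $d=2$. This rules out one type of reduction, but gives no algorithm.
- The two-dimensional problem is $\mathrm{NC}^1$-hard and in P; see the survey [FP].

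I know of no earlier $n^{o(1)}$ bound on space or depth for $d=2$, even for recurrence or for the avalanche caused by one grain. The literature is cited from memory.

**Theorem 1.** Given a planar sandpile, with its edges listed and its heights in binary, in an input of length $n$, the odometer and the final configuration can be computed deterministically in work space
$$2^{O(\sqrt{\log n\,\log\log n})}.$$

By Borodin's simulation [B], uniform circuits of depth of the same form also compute them. The theorem covers the square grid with open boundary. It also covers finite arrays in $\mathbb Z^2$ with unary heights, whose avalanches stay in a polynomially larger square [FP].

**Corollary 2.** If two-dimensional prediction is P-hard under logspace or NC reductions, then
$$\mathrm P\subseteq \mathrm{DSPACE}(n^{o(1)})\quad\text{and}\quad \mathrm{DTIME}(2^{O(n)})\subseteq\mathrm{DSPACE}\big(2^{O(\sqrt{n\log n})}\big).$$

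To see this, compose the reduction with Theorem 1, and pad for the second inclusion. Both inclusions are believed false. The best known general simulation of time $t$ uses space $O(\sqrt{t\log t})$ [W].

Thus, under the standard hypothesis that some problem in $\mathrm{DTIME}(2^{O(n)})$ needs space $2^{\Omega(n)}$, **the two-dimensional sandpile is not P-complete**. Some hypothesis is unavoidable, since an unconditional proof would separate L from P.

**Theorem 3.** Deciding whether a stable configuration on a square grid is recurrent is in $\mathrm{NC}^2$.

I do not prove that general prediction is in NC. The algorithm of Theorem 1 does not run in polynomial time.

**Method.** We maintain a partition of the graph into connected cells. Each cell carries a list of candidates, one of which approximates the odometer there. Simply merging cells would make the lists too long. Our main structural result, Theorem 7, finds paths on which there are few essentially different candidates. Cutting along these paths greatly reduces the number of cells while keeping the lists under control.

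Logarithms are to base 2.

## 2. Monotone networks

A *network* is a graph with vertex set $V$ and maps $F_x:\mathbb Z^V\to\mathbb Z$ such that, for every integer $c\ge0$,
$$f\le g+c\ \text{ on $x$ and its neighbours}\quad\Longrightarrow\quad F_x(f)\le F_x(g)+c. \tag{1}$$

A *box* $\beta=[l,h]$ is given by integer functions $l\le h$. Its *width* is $\max(h-l)$. Let $F^\beta_x$ be $F_x$ truncated to $[l(x),h(x)]$. These maps also satisfy (1).

Iterating $F^\beta$ from $l$ gives an increasing sequence. It ends at a fixed point $u^\beta$, the *solution* of $\beta$. Call $z$ a *supersolution on $K$* if $F_x^\beta(z)\le z(x)$ for all $x\in K$. By induction on the iteration, $u^\beta$ lies below every supersolution on $V$. For sandpiles this is the least action principle [FLP].

**Theorem 4.** Suppose an input of length $n$ specifies a planar network and a box $\beta$ of width $n^{O(1)}$, and the maps $F_x$ can be evaluated in polylogarithmic space. Then $u^\beta$ can be computed in space $2^{O(\sqrt{\log n\log\log n})}$.

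We need two elementary facts.

**Lemma 5.** Let $u=u^\beta$, let $z$ be a supersolution on $K$, and let $c\ge1$ be an integer. No connected component of $\{u-z\ge c\}$ is contained in $K$.

*Proof.* Suppose a component $Q$ is contained in $K$. Put $y=z+c-1$ on $Q$ and $y=u$ elsewhere. Then $y\le u$ and $y\ne u$.

For $x\notin Q$, we have $F^\beta_x(y)\le F^\beta_x(u)=y(x)$. For $x\in Q$, we have $y\le z+c-1$ on $x$ and its neighbours, so $F^\beta_x(y)\le z(x)+c-1=y(x)$. Thus $y$ is a supersolution on $V$, contradicting the minimality of $u$. ∎

**Lemma 6.** If a box $\beta'\subseteq\beta$ contains $u^\beta$, then $u^{\beta'}=u^\beta$.

*Proof.* Write $u,u'$ for the two solutions. Since $F^{\beta'}$ fixes $u$, we have $u'\le u$. Hence $F^\beta(u')\le u$, so truncating $F^\beta(u')$ to $\beta'$ can only increase it. Therefore $F^\beta(u')\le F^{\beta'}(u')=u'$, and $u\le u'$. ∎

**Theorem 4 implies Theorem 1.** Put $F_x=0$ at sinks, and elsewhere put
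$$F_x(f)=\Big\lfloor \frac{\sigma(x)+\sum_{y\sim x}f(y)}{\deg x}\Big\rfloor ,$$
counting neighbours with multiplicity. This satisfies (1). Iterating from $0$ describes a legal toppling schedule, so the odometer $u$ is the solution of every box $[0,h]$ containing it.

Let $L$ be the Laplacian restricted to the non-sinks. The final configuration is $\sigma-Lu$, and it lies between $0$ and $\deg$. Since $L^{-1}$ has nonnegative entries,
$$L^{-1}\sigma-L^{-1}\deg\ \le\ u\ \le\ L^{-1}\sigma .$$
The number $(L^{-1}\deg)(x)$ is the expected time for random walk from $x$ to hit a sink. It is at most $A=2|V||E(G)|$.

Take $h=\lfloor L^{-1}\sigma\rfloor$ and $l=\max(0,h-A)$, with both zero at sinks. Matrix inversion and integer division are in NC, so this box is computable in polylogarithmic space. By Lemma 6 its solution is $u$. ∎

## 3. The escape theorem

In this section $H$ is a simple plane graph with at most $n$ vertices, partitioned into at most $r$ connected *cells*. The set $B$ is a union of cells, $K$ is its complement, and every vertex is joined to $B$ by a path.

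Fix a real $\delta>0$ and an integer $k\ge2$. Let $\mathcal F$ be a finite nonempty family of integer functions on $H$ such that, for all $f,g\in\mathcal F$:

- **(A)** $|f-g|\le k\delta$ everywhere.
- **(M)** If $f(x)-g(x)=c>0$, there is a path from $x$ to $B$ on which $f-g\ge c$. We call it a *ridge*.

A subfamily has *width at most $a$ on $X$* if any two members differ by at most $a$ at each vertex of $X$. The *entropy* of $X$ is the logarithm of the least number of classes in a partition of $\mathcal F$ into subfamilies of width at most $\delta$ on $X$. Entropy is monotone in $X$ and subadditive under unions.

Put $J=\lceil\log_{3/2}k\rceil$ and $a_j=(3/2)^j\delta$. Then $\mathcal F$ has width at most $a_J$ everywhere.

The algorithm will need paths with short descriptions. An *elementary path* is the lexicographically first shortest path between two vertices in a set
$$\{x\in W: f(x)-g(x)\ge c\},$$
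traversed in either direction. Here $W\subseteq K$ is a union of cells, $f,g\in\mathcal F$, and $c\ge0$ is an integer. Taking $f=g$ and $c=0$ gives the whole of $W$.

A *route* is a walk made of at most $2J+1$ elementary paths, each joined to the next by an edge, that ends at a neighbour of $B$.

**Theorem 7.** If every cell has entropy at most $E$, then from every $x\in K$ there is a route of entropy at most
$$D=3JE+76\,r^3J^2k\log(3n).$$

The essential feature is that the coefficient of $E$ does not depend on $r$.

### 3.1 Bundles

Let $C,C'$ be disjoint connected vertex sets. A *crossing* is a path from $C$ to $C'$ whose interior is nonempty and avoids $C\cup C'$. Contract spanning trees of $C$ and $C'$ to points, deleting loops and keeping parallel edges. This gives a cyclic order on the edges entering $C'$.

A *bundle of size $2t$* between $C$ and $C'$ consists of $2t$ crossings with distinct last edges, numbered in the cyclic order of those edges. Their interiors are its *strands*. We require a subfamily $\mathcal G$, a member $z\in\mathcal G$ and a number $a\ge\delta$ such that the pointwise envelopes $v=\max\mathcal G$ and $w=\min\mathcal G$ satisfy
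$$
\begin{aligned}
v-w&\le a&&\text{on all strands},\\
z-w&>2a/3&&\text{on odd strands},\\
v-z&>2a/3&&\text{on even strands}.
\end{aligned}\tag{2}
$$

Strands of opposite parity are disjoint by (2). So are two strands $i\ne j$ of equal parity. Otherwise they and their last edges would contain a simple closed curve through the point $C'$ that avoids $C$ and separates the last edges of crossings $i+1$ and $j+1$. Both of those crossings lead to $C$ without meeting the curve again, which is impossible.

The crossings therefore cut the sphere into $2t$ faces, each between consecutive strands. Call the set of vertices inside such a face a *lane*. We will use the following consequence.

**(L)** A walk avoiding $C\cup C'$ can leave a lane only for one of its two strands. It can leave a strand only for a neighbouring lane or strand.

**Lemma 8.** Let $W$ avoid $C\cup C'$, let $\mathcal G\subseteq\mathcal F$ have width at most $a$ on $W$, where $a\ge\delta$, and let $t\ge2$. At least one of the following holds.

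1. There is a bundle of size $2t$ between $C$ and $C'$ with strands in $W$. If $W\subseteq K$ is a union of cells, the strands can be taken elementary.
2. $\mathcal G$ splits into at most $(3n)^{2t}$ classes such that, for $f,g$ in the same class, no crossing has its interior in $W\cap\{f-g>2a/3\}$.

*Proof.* Fix $z\in\mathcal G$. Label an edge entering $C'$ *odd* if, for some $g\in\mathcal G$, it ends a crossing with interior in $W\cap\{z-g>2a/3\}$. Label it *even* if the same holds with $g-z$ in place of $z-g$. No edge has both labels, by the width bound at its endpoint in $W$.

Cut the cyclic order at a fixed place. If, for some $z$, the labels contain an alternating subsequence of length $2t$, the corresponding crossings form a bundle. Each interior can be replaced by the first shortest path with the same ends in the set that defines it. This gives (1).

Otherwise, for every $z$, extend the labelling to all edges entering $C'$, with at most $2t-2$ changes of label. There are fewer than $3n$ edges, so there are at most $(3n)^{2t}$ such labellings. Classify the members of $\mathcal G$ by them. A crossing with interior in $W\cap\{f-g>2a/3\}$ ends in an edge that is odd for $f$ and even for $g$. So $f$ and $g$ lie in different classes. ∎

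Given a walk and a bundle, list in order the parities of the strands that the walk visits. A *change* is a pair of consecutive unequal entries in this list.

**Lemma 9.** Suppose $x$ lies on an even strand of each of two bundles, possibly with different end sets. There is a walk from $x$ to $B$ with fewer than $6k$ changes for each bundle.

*Proof.* For the first bundle define
$$\varphi_0=v-a/2,\quad\varphi_1=z,\qquad\psi_0=z,\quad\psi_1=w+a/2 .$$
By (2), on a strand of parity $i$,
$$\varphi_i\ge\varphi_{1-i}+\delta/6,\qquad \psi_i\le\psi_{1-i}-\delta/6. \tag{3}$$
Use primes for the second bundle. By symmetry assume $z(x)\ge z'(x)$.

Call $\varphi_i-\psi'_j$ the *gap* in state $(i,j)$. It never exceeds $k\delta$, by (A). If it equals $\gamma>0$ at a vertex, it is at least $\gamma$ along some path from that vertex to $B$. Indeed, $\varphi_i$ is a maximum of members of $\mathcal F$ minus a nonnegative constant, and $\psi'_j$ is a minimum of members plus a nonnegative constant. Apply (M) to members attaining this maximum and minimum at the vertex.

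Start at $x$ in state $(0,0)$, where the gap is at least $\delta/6$, and follow such a path. On meeting a strand of the first bundle whose parity is not $i$, switch $i$. On meeting a strand of the second whose parity is not $j$, switch $j$. After switching, follow a new such path from the current vertex.

By (3), each switch raises the gap by at least $\delta/6$. So there are fewer than $6k$ switches, and the walk reaches $B$. Every change is a switch. ∎

### 3.2 A large bundle contains a strand of small entropy

**Lemma 10.** Let $C,C'$ be cells of entropy at most $E$, joined by a bundle of size $24rJk$ with strands in $K$. Some strand has entropy at most
$$E^*=2E+52Jk\log(3n).$$

*Proof.* Each cell of $B$ other than $C,C'$ lies in a single lane, by (L). Cut the cyclic sequence of lanes, at even strands, into $r$ blocks of $24Jk$ lanes. Some block contains no vertex of $B$. Renumber, preserving parity, so that its strands are $P_i$ for $|i|\le12Jk$.

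For $0\le j\le J$, let $Z_j$ consist of the strands with $|i|\le12jk$ and the lanes between them. Thus $Z_0=P_0$ and $Z_J\cap B=\emptyset$. A *band* is the set $W$ of vertices strictly between $P=P_{12ik}$ and $P'=P_{12(i+1)k}$, where $-J\le i<J$.

*Claim. No bundle of size $26k$ between $P$ and $P'$ has its strands in $W$.*

Suppose there is one, with strands $Q_s$. Each of $C,C'$ lies in a single lane of this second bundle. Choose an even $s$ such that neither of those lanes lies between $Q_{s-6k}$ and $Q_{s+6k}$. This is possible because each lane excludes $6k$ of the $13k$ even indices.

By (L), $Q_s$ meets the even strand $P_{12ik+6k}$ at some vertex $x$. Consider any walk from $x$ to $B$. It must leave $W$, so it has a first vertex in $P\cup P'\cup C\cup C'$.

- If that vertex is in $P\cup P'$, the walk has made at least $6k$ changes for the first bundle, by (L).
- If it is in $C\cup C'$, the walk has avoided $P\cup P'$ and passed $Q_{s-6k}$ or $Q_{s+6k}$. It has made at least $6k$ changes for the second bundle.

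This contradicts Lemma 9 and proves the claim.

Now split $\mathcal F$ into at most $2^{2E}$ classes of width at most $\delta$ on $C\cup C'$. They have width at most $a_J$ on $Z_J$.

Suppose a class has width at most $a_j$ on $Z_j$, where $j\ge1$. Apply Lemma 8 with $a=a_j$ and $2t=26k$ to each of the two bands in $Z_j\setminus Z_{j-1}$. By the claim, alternative (2) holds both times. The common refinement has at most $(3n)^{52k}$ subclasses.

Each subclass has width at most $a_{j-1}$ on $Z_{j-1}$. Otherwise two of its members have a ridge from $Z_{j-1}$ to $B$ on which $f-g>a_{j-1}=2a_j/3$. This ridge avoids $C\cup C'$ because $a_{j-1}\ge\delta$. By (L) it crosses one of the two bands, contrary to alternative (2).

After $J$ refinements, all classes have width at most $\delta$ on $P_0$. There are at most $2^{E^*}$ of them. ∎

### 3.3 Proof of Theorem 7

Call two cells *linked* if they are adjacent, or if some crossing between them has as its interior an elementary path of entropy at most $E^*$. The *depth* of a cell is the least number of links leading from it to a cell of $B$. Let $U_d$ be the union of the cells of depth at least $d$.

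For $d=1,\dots,J+1$, we partition $\mathcal F$ into classes of width at most $a_{J+1-d}$ on $U_d$. For $d=1$ one class suffices.

Take a class at stage $d\le J$. Put $a=a_{J+1-d}$ and $W=U_d\setminus U_{d+1}$. Apply Lemma 8 with $2t=24rJk$ to every pair of cells $C,C'$ of depths greater than $d$ and less than $d$, respectively. Such cells are not linked, so Lemma 10 excludes alternative (1). Take the common refinement of these at most $r^2$ partitions.

Adjacent cells differ in depth by at most one. So every ridge from $U_{d+1}$ to $B$ contains a crossing for one of these pairs, with interior in $W$. The refined classes therefore have width at most $2a/3$ on $U_{d+1}$, as required.

Counting classes shows that $U_{J+1}$ has entropy at most $24r^3J^2k\log(3n)$.

Now let $x\in K$. If $x\in U_{J+1}$, first follow an elementary path within $U_{J+1}$ to a neighbour of its complement. Then follow at most $J$ links to $B$, using an elementary path inside each of the at most $J$ cells of positive depth on the way. This is a route, and its entropy is at most
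$$24r^3J^2k\log(3n)+J(E+E^*)\le D.\qquad∎$$

## 4. Cutting along routes

The next lemma adapts the Sperner argument of Pilipczuk and Siebertz and of Dujmović et al. [DJ+].

Let $H$ be planar, and let $B$ be a union of $b\ge1$ disjoint connected cells. For each $x\notin B$, fix a walk $\pi(x)$ in $H-B$ from $x$ to a neighbour of $B$.

We remove sets called *tripods* in successive steps. A step selects at most three vertices outside $B$ and the earlier tripods. Its tripod is the union of the longest initial segments of their walks that avoid the earlier tripods. A tripod has at most three connected components.

**Lemma 11.** There is a sequence of at most $5b$ steps after which every component of the rest of $H-B$ is adjacent to at most five sets among the tripods and the cells of $B$.

*Proof.* We may add edges, keeping planarity and keeping the walks fixed, since this only strengthens the conclusion. So assume $H$ is connected. Contract each cell of $B$ to a vertex, called a *terminal*. Each tripod we choose will be connected in the augmented graph and will also be contracted to a terminal. Every other vertex has a *destination*, the first terminal its walk leads to. A terminal is its own destination.

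Suppose the terminals induce a disconnected graph, and let $T$ be one component. Some edge joins a vertex with destination in $T$ to a vertex with destination outside $T$. Its ends are not both terminals. Selecting its non-terminal ends gives a connected tripod that joins $T$ to another component. After at most $b-1$ such steps the terminals are connected, and there are at most $2b-1$ of them.

If there is only one terminal, we are done. Otherwise cut the sphere open along a spanning tree of the terminals. This gives a disc with $p\le4b$ copies of terminals on its boundary and none inside. We show by induction that such a disc needs at most $\max(0,p-4)$ steps.

For $p\le5$ no step is needed. For $p\ge6$, delete parallel edges and edges between terminals, add the boundary cycle, and triangulate the disc. Colour the terminals in three consecutive arcs, each of at least two vertices. Give every other vertex the colour of its destination.

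By Sperner's lemma some triangle has all three colours. Select its non-terminal vertices and contract their tripod to a terminal $y$. If all three vertices are terminals, insert a dummy terminal $y$ in the triangle, adjacent to all three. In both cases $y$ is adjacent to a terminal of each colour.

Three such edges split the disc into three discs, with $p_1,p_2,p_3$ terminals. Each misses one arc, so $3\le p_i<p$. Also $\sum(p_i-3)=p-3$. Hence at least two of the $p_i$ exceed 3, and the number of steps is at most
$$1+\sum_{p_i>3}(p_i-4)\le p-4.\qquad∎$$

## 5. The algorithm

We compose space-bounded procedures in the usual way. Intermediate results are not stored: a procedure obtains each bit of its input by calling the procedure that produces it. Space then adds along a chain of calls. A batch of independent calls costs the space of one call plus an index.

The following can be computed in space polylogarithmic in the size of the graph concerned.

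- Reachability, distances and first shortest paths, by Savitch's theorem.
- A maximal independent set, since this problem is in NC [KW].
- An *$r$-division* of a planar graph with $M>r$ vertices, for $r$ above an absolute constant [Fr]. This is a cover by *regions* of at most $r$ vertices, such that every edge lies in a region and $\sum_\rho b_\rho=O(M/\sqrt r)$. Here $b_\rho$ counts the vertices that region $\rho$ shares with other regions.

For the last item, Frederickson's construction applies the planar separator theorem to depth $O(\log M)$, putting the separator in both halves. The separator of [LT] consists of at most two levels of a breadth-first tree and two tree paths. So it can be found by testing polynomially many candidates.

Fix a planar network and a box $\beta=[l,h]$ of width $A\ge1$, with solution $u$. By padding assume $A<n$, and by adding edges assume the graph is connected.

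An *atlas* with parameters $(M,E,\eta)$ is a partition of $V$ into $M$ connected cells, each with a list of at most $2^E$ integer functions on it. The functions take values in $\beta$, and some entry of each list is within $\eta$ of $u$ throughout the cell. The algorithm does not know which entry that is.

### 5.1 One round

**Proposition 12.** Let $M>r$ and $k\delta\ge A$, and let $D$ be as in Theorem 7. From an atlas with parameters $(M,E,\delta/4)$ one can compute an atlas with parameters
$$\big(O(M/\sqrt r),\ 45D,\ 9\delta/4\big).$$
This takes space $D^{O(1)}$ and one batch of independent calls that solve boxes of width at most $\delta$.

*Proof.* For the analysis, fix a *good* entry in each list, within $\delta/4$ of $u$.

Contracting the cells gives a planar graph. Take an $r$-division of it. For one region, let $H$ be the subgraph induced by its cells, let $B$ be the union of its shared cells, and let $K$ be the rest. All neighbours of $K$ lie in $H$. Since the graph is connected and $M>r$, every vertex of $H$ is joined to $B$ within $H$. We perform Steps 1–3 in every region.

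**Step 1: correct all guesses.** Each choice of one entry per cell of the region gives a function $g$ on $H$. Solve the box that prescribes

- the values in $\beta$ within $\delta/2$ of $g$, on $K$;
- the value $g$, on $B$;
- the value $l$, outside $H$.

Its width is at most $\delta$. Call the result a *candidate* if it is a supersolution for $\beta$ on $K$.

Suppose $g$ consists of the good entries. Let $u^*$ be the solution of the box that agrees with $\beta$ on $K$ and is as above elsewhere. Both $u$ and $u^*$ are supersolutions for $\beta$ on $K$, and $|u-u^*|\le\delta/4$ on $B$. Lemma 5, applied in both directions, gives
$$|u-u^*|\le\delta/4\quad\text{on }H. \tag{4}$$
Thus $|u^*-g|\le\delta/2$. By Lemma 6 the call for $g$ returns $u^*$, so $u^*$ is a candidate.

**Step 2: enforce (M).** Let $\mathcal F$ consist of the candidates $f$ for which (M) holds for $f-f'$, for every candidate $f'$. This is a reachability test. By Lemma 5, $u^*\in\mathcal F$.

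The family $\mathcal F$ has at most $2^{rE}$ members and satisfies (A) and (M). Members arising from the same entry on a cell differ by at most $\delta$ there. So each cell has entropy at most $E$, and Theorem 7 applies.

**Step 3: cut the region.** For any route, compute a maximal set of members of $\mathcal F$ whose pairwise sup-distances on the route exceed $\delta$. This is a maximal independent set problem. Call the result the *net* of the route. On the route, every member of $\mathcal F$ is within $\delta$ of a member of the net. If the route has entropy at most $D$, its net has at most $2^D$ members.

For $x\in K$, let $\pi(x)$ be the first route from $x$ whose net has at most $2^D$ members. One exists by Theorem 7. Then find, by exhaustive search, a sequence of steps as in Lemma 11.

**Step 4: make lists.** The *skeleton* consists of all shared cells and all connected components of tripods, over all regions. It has
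$$m\le16\sum_\rho b_\rho=O(M/\sqrt r)$$
cells. Call the components of its complement *pockets*. Each pocket lies in the set $K$ of one region and is adjacent to between 1 and 15 skeleton cells.

Shared cells keep their lists. A component of a tripod gets one entry for each choice of a net member on each of the tripod's routes. Where routes overlap, use the first. These lists have at most $2^{3D}$ entries. Each contains an entry within $\delta$ of its region's $u^*$; fix one and call it good. The good entry of a shared cell equals $u^*$ there, for every region containing it.

Consider a pocket $Y$ and a choice of entries on the adjacent skeleton cells. Extend this choice to $Y$ by the first $f\in\mathcal F$ that is within $\delta$ of it at all outside neighbours of $Y$. If there is no such $f$, use $l$.

For the good entries, $u^*$ qualifies. The chosen $f$ then satisfies $|f-u^*|\le2\delta$ at the outside neighbours of $Y$, and hence on $Y$ by (M). By (4), its error on $Y$ is at most $9\delta/4$.

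**Step 5: form the new cells.** Each pocket adjacent to at least three skeleton cells becomes a cell. If there are $p$ of these, Euler's formula for bipartite planar graphs gives $3p\le2(m+p)$, so $p\le2m$.

A pocket with one neighbour is absorbed by that neighbour. For pockets with exactly two neighbours, the pairs of neighbours form a simple planar graph on the skeleton. Orient it with outdegrees at most 11, by repeatedly deleting all vertices of degree at most 11. Each pass removes at least half the vertices, so this takes polylogarithmic space. Absorb each such pocket into the tail of its edge.

There are now at most $3m$ cells, all connected. By Step 4, a function on any one of them is specified by entries on at most 15 skeleton cells. List all these functions. There are at most $2^{45D}$, and the good entries give error at most $9\delta/4$.

**Space.** Only Step 1 solves boxes. A candidate has an index of $O(rE)$ bits, and a route has a description of $O(J(r+rE+\log n))$ bits. The independent set computations are on graphs with at most $2^{rE}$ vertices. A sequence of steps has $O(r\log n)$ bits and is evaluated by composing at most $5r$ procedures. Since $D\ge\max(r,E,J,\log n)$, all of this takes space $D^{O(1)}$. ∎

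### 5.2 Proof of Theorem 4

We may assume $n$ is large. Put
$$\lambda=\big\lceil\sqrt{\log n\log\log n}\,\big\rceil,\qquad r=k=2^\lambda,\qquad R=\lceil3\log n/\lambda\rceil .$$
These stay fixed throughout a recursion on the width $A$. A box of width $0$ is solved by returning $l$.

For $A\ge1$ put $\delta_i=9^iA/k$. Start with singleton cells, each listing all its values in $\beta$. This atlas has $E_0=\lceil\log n\rceil$ and error $0\le\delta_0/4$. Apply Proposition 12 with $\delta_0,\delta_1,\dots$ until at most $r$ cells remain. Each round divides the number of cells by at least $r^{1/3}$, so there are at most $R$ rounds.

We have $J=O(\lambda)$, $R\log J=O(\lambda)$ and $R=o(\lambda)$. The recurrence $E_{i+1}=135JE_i+2^{O(\lambda)}$ therefore gives, for all $i\le R$,
$$E_i\le2^{O(\lambda)},\qquad\text{and also}\qquad \delta_i\le A/\sqrt k .$$

When at most $r$ cells remain, say after $i$ rounds, enumerate all choices $g$ of entries. For each, solve the box of values in $\beta$ within $\delta_i/2$ of $g$. Keep the results that are supersolutions for $\beta$ on $V$. All of them are at least $u$, and by Lemma 6 one equals $u$. Output their pointwise minimum.

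Let $S(A)$ bound the space for widths at most $A$. The computation is a composition of at most $R+1$ stages, each with one batch of recursive calls. Hence
$$S(A)\le(R+1)\Big(S\big(\lfloor A/\sqrt k\rfloor\big)+2^{O(\lambda)}\Big).$$
The recursion has depth $O(\log n/\lambda)$, and $\log(R+1)=O(\log\log n)$. Therefore
$$S(A)\le2^{O(\lambda+\log n\log\log n/\lambda)}=2^{O(\lambda)}.$$
This proves Theorem 4, and with it Theorem 1. ∎

## 6. Recurrence: proof of Theorem 3

Let $\Lambda\subset\mathbb Z^2$ be a square, and let $0\le\sigma\le3$ on $\Lambda$. A nonempty set $U\subseteq\Lambda$ is *forbidden* if every $x\in U$ has more than $\sigma(x)$ neighbours in $U$. By the burning criterion [D, MD], $\sigma$ is recurrent exactly when there is no forbidden set.

Suppose $U$ is a maximal forbidden set. Then $\mathbb Z^2\setminus U$ has no finite component. Such a component could be added to $U$, and each added vertex would have four neighbours in the enlarged set.

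Split $U$ into maximal vertical segments, and call two segments adjacent if a horizontal edge joins them. This graph of segments is a forest. Indeed, a cycle of segments would give a simple lattice cycle in $U$. A leftmost segment of the cycle is joined to two different segments in the next column. Between the two joining edges, that column contains a point outside $U$. The leftward ray from this point crosses the lattice cycle exactly once. So the point lies in a finite component of $\mathbb Z^2\setminus U$, a contradiction.

Consider the following alternating logspace procedure. It receives a vertical segment $I\subseteq\Lambda$ and possibly a parent segment, and scans $I$ upwards.

- In each neighbouring column it keeps one current segment, initially empty. At any position it may replace this by a guessed vertical segment of $\Lambda$ in that column.
- At each $x\in I$, it checks that more than $\sigma(x)$ neighbours of $x$ lie in $I$ or in the two current segments.
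- Whenever it guesses a segment other than the parent, it branches universally. One branch continues the scan. The other runs the procedure on the new segment, with parent $I$.

Start by guessing a nonempty segment with no parent. In any finite accepting computation tree, the union of the scanned segments is forbidden. Conversely, a maximal forbidden set gives an accepting tree that scans each segment of one component of its forest once. This tree has polynomial size.

Ruzzo [R] proved that alternating logspace with accepting trees of polynomial size equals LOGCFL, which is contained in $\mathrm{NC}^2$. So non-recurrence is in $\mathrm{NC}^2$, and this class is closed under complement. ∎
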